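\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sg}{\mathsf{s}}
\newcommand{\wt}{\mathsf{w}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The dilute Fermi gas beyond the Huang--Yang formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state energy density of the three-dimensional spin $1/2$ Fermi gas at low density $\rho$, up to an error $o(\rho^{8/3})$. The interaction is any nonnegative radial potential of finite range, and the spin polarization is arbitrary. In particular, we prove the Huang--Yang formula for hard spheres, with a remainder of the optimal order $\rho^{8/3}$. We also identify the term of that order, which involves the effective range and the $p$-wave scattering length. The lower bound is obtained by completing squares twice. The upper bound combines a quasi-bosonic trial state with a random deletion of close pairs, which imposes a hard core directly in the thermodynamic limit.
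\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the low density expansion of the ground state energy of spin $1/2$ fermions in three dimensions, with a repulsive interaction of finite range. Take $\hbar=1$ and mass $1/2$. Suppose for the moment that both spin components have density $\rho/2$, and let $k_F=(3\pi^2\rho)^{1/3}$. In the thermodynamic limit, the energy density is predicted to be:
\begin{equation}\label{eq:intro}
e=\rho k_F^2\Big[\frac35+\frac{2}{3\pi}k_Fa+\frac{4(11-2\log2)}{35\pi^2}(k_Fa)^2+\Big(c_3a^3+\frac{a^2r_e}{10\pi}+\frac{3a_p^3}{5\pi}\Big)k_F^3+\dots\Big]\;.
\end{equation}
The first term is the energy of the free gas. The next two depend on the potential only through its scattering length $a$; the one of order $\rho^{7/3}$ was derived for hard spheres by Huang and Yang \cite{HY}. This universality ends at order $\rho^{8/3}$, where the effective range $r_e$ and the $p$-wave scattering length $a_p$ appear. The prediction at this order goes back to de Dominicis and Martin \cite{DM}. See \cite{HF} for its history and for the numerical value $c_3\approx0.018$, and \cite{Ch} for unequal spin densities.

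The first two terms of (\ref{eq:intro}) were proved by Lieb, Seiringer and Solovej \cite{LSS}, for a class of potentials that contains hard spheres. Falconi, Giacomelli, Hainzl and Porta \cite{FGHP} gave a proof based on Bogoliubov theory. For smooth potentials, they bounded the remainder by $C\rho^{2+2/9}$ from above and by $-C\rho^{2+1/9}$ from below. Giacomelli \cite{G1,G2} reduced it to $O(\rho^{7/3})$. The Huang--Yang term was then established by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2}, for square integrable potentials and comparable spin densities. Their errors are $O(\rho^{7/3+1/9})$ in the upper bound and $O(\rho^{7/3+1/120})$ in the lower bound. Related results concern the Gross--Pitaevskii regime and positive temperature \cite{CWZ}, and two dimensions \cite{HSS}. For the fully polarized gas, the $p$-wave term is the leading interaction energy, and it was obtained by Lauritsen and Seiringer \cite{LS1,LS2}.

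For hard spheres the Huang--Yang formula has, to our knowledge, remained open. The closest result is the upper bound of Lauritsen \cite{La}, with error $O(\rho^{7/3-\delta})$ for every $\delta>0$. The analogous problem for bosons is settled by the lower bound of Fournais and Solovej \cite{FS} and the recent upper bound of Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS}.

Here we prove the expansion through order $\rho^{8/3}$, for all nonnegative radial potentials of finite range and all polarizations.

Several of our tools come from the works just mentioned. Trial states generated by operators quartic in the fermions were used in \cite{FGHP}. Generators with Bethe--Goldstone denominators, and their representation as integrals over an auxiliary time, are from \cite{GHNS1}. Completing a square with an operator cubic in the fermions is the method of \cite{GHNS2}, which builds on \cite{CHN,FS}. We add two ingredients. The first is a second completion of squares, which resolves the short distance structure of the state to one more order, with constants that depend only on the range of the potential. The second concerns the hard core. As in \cite{BBCOS,HSS}, we use a Jastrow factor to pass to a softer potential. However, we read its square as the probability that no particle is deleted in a random experiment, similar to Mat\'ern's thinning of point processes \cite{Ma}. Keeping all outcomes of the experiment gives a mixed state that is exactly normalized, so that neither small boxes nor a cluster expansion are needed.

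Section \ref{sec:res} contains the statement of the theorem. Section \ref{sec:fock} sets up particles and holes and the basic operator estimates, and Section \ref{sec:T} introduces the correlation structure. In Section \ref{sec:id} we derive a formula for the energy of a general state. It is used in Section \ref{sec:low} for the lower bound and in Section \ref{sec:up} for the upper bound. Appendix \ref{app:scat} deals with the scattering equation, and Appendix \ref{app:vac} with the explicit integrals.

\section{Main result}\label{sec:res}

Let $V:\mathbb R^3\to[0,\infty]$ be measurable and radial, with $V(x)=0$ for $|x|>R$. On the torus $\Lambda_L$ of side $L$, consider the quadratic form of
\begin{equation}
H=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j)
\end{equation}
on $L^2(\Lambda_L)^{\wedge N_\up}\otimes L^2(\Lambda_L)^{\wedge N_\dn}$, with $V$ periodized. Let $E_L(N_\up,N_\dn)$ be its ground state energy. We use the following standard fact \cite{Ru,Ro}. For $\rho_\sigma\ge0$ with $\rho=\rho_\up+\rho_\dn$ small compared to $R^{-3}$, the limit
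\begin{equation}\label{eq:TL}
e(\rho_\up,\rho_\dn)=\lim_{L\to\infty,\ N_\sigma/L^3\to\rho_\sigma}L^{-3}E_L(N_\up,N_\dn)
\end{equation}
exists, and it is a continuous convex function.

The scattering lengths are defined by:
\begin{equation}\label{eq:scat}
8\pi a=\min_{1-f\in\dot H^1}\int\big(2|\nabla f|^2+Vf^2\big)\;,\qquad 8\pi a_p^3=\min_{x_i-h_i\in\dot H^1}\int\big(2|\nabla(x_i-h_i)|^2+Vh_i^2\big)\;.
\end{equation}
We denote the minimizers by $f$ and $h=(h_1,h_2,h_3)$. The effective range is given by Bethe's formula:
\begin{equation}\label{eq:re}
2\pi a^2r_e=\int\big[(1-a/|x|)^2-f(x)^2\big]dx\;.
\end{equation}
For hard spheres, $a=a_p=R$ and $r_e=2R/3$.

Let $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and $\int_k=(2\pi)^{-3}\int dk$. For momenta with $k+k'=q+q'$, set:
\begin{equation}
D=k^2+k'^2-q^2-q'^2\;,\qquad w=D^{-1}\,\mathbf 1\big(|q|\le k_\up<|k|,\ |q'|\le k_\dn<|k'|\big)\;.
\end{equation}
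With the fourth momentum fixed by conservation, define:
\begin{gather*}
I_{pp}(q,q')=\int_k\Big(\frac{2\cdot\mathbf 1(|q|\le k_\up,|q'|\le k_\dn)}{|k-k'|^2}-w\Big)\;,\\
I_{hh}(k,k')=\int_qw\;,\qquad I_\up(q,k')=\int_kw\;,\qquad I_\dn(q',k)=\int_{k'}w\;,
\end{gather*}
and, with norms taken in the same measure:
\begin{equation}
\cF_2=\int_q\int_{q'}I_{pp}\;,\qquad \cF_3=\|I_{pp}\|_2^2+\|I_{hh}\|_2^2-\|I_\up\|_2^2-\|I_\dn\|_2^2\;.
\end{equation}
These quantities are finite (Appendix \ref{app:vac}) and independent of $V$. They are homogeneous in $(k_\up,k_\dn)$, of degrees $7$ and $8$.

\begin{theorem}\label{thm}
Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and compactly supported. Then $e(\rho_\up,\rho_\dn)=e_*+o(\rho^{8/3})$ as $\rho\to0$, uniformly in $\rho_\up/\rho\in[0,1]$, where:
\begin{align}
e_*&=\frac35\sum_\sigma\rho_\sigma k_\sigma^2+8\pi a\rho_\up\rho_\dn+(8\pi a)^2\cF_2+(8\pi a)^3\cF_3+e_r+e_p\;,\label{eq:estar}\\
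e_r&=\frac{3\pi}5a^2r_e\,\rho_\up\rho_\dn(k_\up^2+k_\dn^2)\;,\qquad e_p=\frac{6\pi}5a_p^3\Big[\rho_\up\rho_\dn(k_\up^2+k_\dn^2)+2\sum_\sigma\rho_\sigma^2k_\sigma^2\Big]\;.\nonumber
\end{align}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] After a shift of the integration variable, $(8\pi a)^2\cF_2$ is the Huang--Yang integral, which is evaluated in closed form in \cite{GHNS1}. The last three terms of (\ref{eq:estar}) are of order $\rho^{8/3}$. Hence the Huang--Yang formula holds with remainder $O(\rho^{8/3})$, also for hard spheres, and this order cannot be improved in general.
\item[(ii)] For equal densities, $e_r$ and $e_p$ are the corresponding terms of (\ref{eq:intro}). The summands of $\cF_3$ are the particle-particle, hole-hole and particle-hole contributions of third order perturbation theory. We have not recomputed their numerical values.
\item[(iii)] We do not prove a rate for the remainder. Formal calculations \cite{WDS} suggest that it is $O(\rho^3)$.
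\end{itemize}
\end{remark}

\section{Second quantization}\label{sec:fock}

\subsection{Units and notation}

We rescale lengths so that $\max_\sigma k_\sigma=1$. The potential is then supported in $|x|\le\eps$, where $\eps\to0$ is the product of $R$ and the original $\max_\sigma k_\sigma$. We have to prove that $e=e_*+o(\eps^3)$.

Unless stated otherwise, $V$ is bounded. Let $\varphi=1-f$ and $g=Vf\ge0$. By Appendix \ref{app:scat}:
\begin{equation}\label{eq:sc}
\begin{gathered}
-2\Delta\varphi=g\;,\qquad\int g=8\pi a\le8\pi\eps\;,\\
-2\Delta(x-h)=Vh\;,\qquad\int Vh_ix_j=8\pi a_p^3\delta_{ij}\;,\qquad\int V|h|\le C\eps^2\;.
\end{gathered}
\end{equation}
We use the following conventions.
\begin{itemize}
\item The limit $L\to\infty$ is taken first. We write $\int_k$ also for $L^{-3}\sum_{k\in(2\pi/L)\mathbb Z^3}$, and we omit the errors in Riemann sums, which vanish in this limit.
\item $K\ge8$ is a momentum cutoff, which stays fixed as $\eps\to0$. Constants $C$ and $O(\cdot)$ are universal, while $C_K$ and $O_K(\cdot)$ depend only on $K$. \emph{None of them depends on $V$.}
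\item We set $\ell=|\log\eps|$. For a pair of positions we write $x=z+u/2$ and $y=z-u/2$, with $z\in\Lambda_L$ and $u\in\mathbb R^3$.
\item $\vartheta:\mathbb R^3\to[0,1]$ is smooth and radial, equal to $0$ for $|k|\le1$ and to $1$ for $|k|\ge2$. We set $\vartheta_\kappa=\vartheta(\cdot/\kappa)$.
\end{itemize}

\subsection{Particles and holes}

By (\ref{eq:TL}) we may take $N_\sigma$ to be the number of momenta with $|k|\le k_\sigma$. Let $\Omega$ be the Slater determinant that fills them. In terms of the usual operators $\hat a_{k\sigma}$, we define four \emph{types} $\alpha\in\{b\!\up,b\!\dn,c\!\up,c\!\dn\}$ of excitations:
\[
\hat d_{k,b\sigma}=\hat a^*_{-k,\sigma}\quad(|k|\le k_\sigma,\text{ holes})\;,\qquad\hat d_{k,c\sigma}=\hat a_{k\sigma}\quad(|k|>k_\sigma,\text{ particles})\;.
\]
They satisfy the canonical anticommutation relations and annihilate $\Omega$. A \emph{line} of type $\alpha$ is a function $\lambda$ on the momenta of that type, and $\|\lambda\|_p$ is its norm with respect to $\int_k$. We set:
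\[
d_{x\alpha}(\lambda)=L^{-3/2}\sum_k\lambda(k)e^{ik\cdot x}\hat d_{k\alpha}\;.
\]
We also write $b_{x\sigma}(\lambda)$ and $c_{x\sigma}(\lambda)$ for these fields, and we omit $\lambda=1$. Thus $a_{x\sigma}=b^*_{x\sigma}+c_{x\sigma}$. A field is called \emph{slow} if $|\lambda|\le\mathbf 1(|k|\le8K)$.

\begin{definition}
A normalized $\Psi\in H^1$ with particle numbers $N_\up,N_\dn$ is admissible if it is an eigenvector of the total momentum. Its density of excitations is $n=\sum_\alpha\int_k\|\hat d_{k\alpha}\Psi\|^2$.
\end{definition}

From now on $\Psi$ is admissible. It has as many holes as particles of each spin, so $n\le C$. Since a particle and a hole of equal spin cannot have total momentum zero, we have for all lines:
\begin{equation}\label{eq:anom}
\langle\Psi,b_{x\sigma}(\lambda)c_{y\sigma}(\lambda')\Psi\rangle=0\;.
\end{equation}

Our operators come in families of translates, $X_z=\sum_Pe^{iP\cdot z}X_P$, and we often omit $z$. We say that $X$ \emph{carries} those momenta $P$ for which $X_P\neq0$. Components with different $P$ map $\Psi$ to orthogonal vectors. Therefore $\langle X,X'\rangle_\Psi:=\langle X_z\Psi,X_z'\Psi\rangle$ and $\|X\|_\Psi:=\|X_z\Psi\|$ do not depend on $z$. We write $\mu\star X$ for the family with components $\mu(P)X_P$, that is, for the convolution of $X$ with the kernel $\check\mu$. Then:
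\begin{equation}\label{eq:mult}
\|\mu\star X\|_\Psi\le\|\mu\|_\infty\|X\|_\Psi\;,\qquad\|\mu\star X\|\le\|\check\mu\|_{L^1}\|X\|\;.
\end{equation}
For families that also depend on two spins and on $u$, let:
\[
(X,X')_\Psi=\frac12\sum_{\sigma,\sigma'}\int du\,\langle X_{\sigma\sigma'}(u),X'_{\sigma\sigma'}(u)\rangle_\Psi\;.
\]
Put $A_{\sigma\sigma'}(u)=a_{y\sigma'}a_{x\sigma}$, $\omega(k)=|k^2-k_\sigma^2|+\eps^2$ and $\mathbb H_0=\sum_{k,\alpha}\omega(k)\hat d_{k\alpha}^*\hat d_{k\alpha}$. As the particle numbers are fixed:
\begin{equation}\label{eq:H}
L^{-3}\langle\Psi,H\Psi\rangle=\frac35\sum_\sigma\rho_\sigma k_\sigma^2+L^{-3}\langle\Psi,\mathbb H_0\Psi\rangle-\eps^2n+(A,VA)_\Psi\;.
\end{equation}

Let $m_b(t)=(1+t)^{-1/2}$ and $m_c(t)=t^{-1/2}+t^{-3/4}$. For $L$ large, $\int_k\mathbf 1(\omega\le s)\le C(s+s^{3/2})$ for all $s>0$. This gives:
\begin{equation}\label{eq:lines}
\|\omega^je^{-t\omega}\|_p\le Ct^{-j}m_c(t)^{2/p}e^{-\eps^2t/2}\;,\qquad0\le j\le1\;,\quad p=1,2,\infty\;.
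\end{equation}
For holes, $t^{-j}$ and $m_c$ can be replaced by $(1+t)^{-j}$ and $m_b$. The same is true for particles restricted to a bounded set of momenta, with a constant depending on that set. We shall often use that $\int_0^\infty m_b^2m_c\,dt<\infty$ and $\int_0^\infty m_bm_ce^{-\eps^2t/2}dt\le C\ell$. Finally, for $\kappa\ge2$:
\begin{equation}\label{eq:L1}
\|(\vartheta_\kappa e^{-t\omega})^\vee\|_{L^1}\le Ce^{-\kappa^2t/2}\;,
\end{equation}
and likewise for $\vartheta_\kappa^2$. If $\kappa^2t\le1$, this holds because the heat kernel and $(1-\vartheta_\kappa)^\vee$ are bounded in $L^1$. If $\kappa^2t>1$, rescale by $\kappa$ and bound the $L^1$ norm by the $H^2$ norm of the symbol.

\subsection{Estimates for monomials}

A \emph{monomial} of degree $m$ is a family $M_z=\prod_{i=1}^md_{z+v_i,\alpha_i}(\lambda_i)$. We have $\|d_x(\lambda)\|=\|\lambda\|_2$. Moreover, for each $i$:
\begin{equation}\label{eq:act}
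\|M\|_\Psi\le\sqrt n\,\|\lambda_i\|_\infty\prod_{j\ne i}\|\lambda_j\|_2\le\sqrt n\,|M|\;,\qquad|M|:=\max_i\|\lambda_i\|_\infty\prod_{j\ne i}\|\lambda_j\|_2\;.
\end{equation}
When we use the first bound, we say that line $i$ \emph{acts on} $\Psi$.

By Wick's theorem, a product $M_zN^*_{z'}$ is the sum of $\pm N_{z'}^*M_z$ and of terms $\pm\check\mu(z-z')N'^*_{z'}M'_z$. In each of these terms, $j\ge1$ lines of $M$ are contracted with lines of $N$ of the same types, and $M',N'$ consist of the remaining lines. Let $\mu_1,\dots,\mu_j$ be the products of the contracted pairs of lines, in any order. Then $\check\mu$ is a product of translates of the $\check\mu_i$, so that:
\begin{equation}\label{eq:wick}
\|\mu\|_\infty\le\|\mu_1\|_\infty\prod_{i\ge2}\|\mu_i\|_1\;,\qquad\|\check\mu\|_{L^1}\le\|\mu_1\|_2\|\mu_2\|_2\prod_{i\ge3}\|\mu_i\|_1\quad(\text{if }j\ge2)\;.
\end{equation}
We say that $Y$ has \emph{degree} $m$ and \emph{weight} $\wt$ if it is a sum or integral of operators $\mu\star M^*$ with $M$ of degree $m$, and the corresponding sum or integral of $\|\mu\|_\infty|M|$ is at most $\wt$. Here $\mu$ may be restricted to the momenta carried by $M^*$.

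\begin{lemma}\label{lem:mon}
(a) If $Y,Y'$ have degree $2$ and weights $\wt,\wt'$, then $|\langle Y,Y'\rangle_\Psi-\langle Y,Y'\rangle_\Omega|\le C\wt\wt'n$. If $Y$ only carries momenta $|P|\le P_0$, with $P_0\ge1$, then $\|Y\|_\Psi\le CP_0^{3/2}\wt$.

(b) If $M$ has odd degree, then for every vector $\Xi$:
\[
\|(\mu\star M^*)_z\Xi\|^2\le\|\mu\|_2^2\sum\|\mu'\|_\infty\sup_{z'}\|M'_{z'}\Xi\|\sup_{z'}\|M''_{z'}\Xi\|\;.
\]
The sum runs over the terms $\pm\check\mu'M'^*M''$ with at least one contraction in the expansion of $MM^*$.
\end{lemma}
\begin{proof}
(a) It suffices to consider $\langle M^*,\mu\star N^*\rangle_\Psi$. The fully contracted terms give the value in $\Omega$. The uncontracted term is bounded by (\ref{eq:mult}) and (\ref{eq:act}). If one pair $\lambda,\lambda'$ is contracted, the resulting multiplier is bounded by $\|\mu\|_\infty\|\lambda\|_2\|\lambda'\|_2$, and the two other lines act on $\Psi$. The second claim follows from the first and from $\|\mu\star M^*\|_\Omega\le C\|\mu\|_2|M|$.

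(b) Since the degree is odd, the uncontracted term equals $-\|(\mu\star M^*)_z^*\Xi\|^2\le0$. In each other term, convolution with $\check\mu'$ has norm $\|\mu'\|_\infty$ on $L^2(dz')$, and $\|\check\mu\|_{L^2}=\|\mu\|_2$.
\end{proof}

\section{The correlation structure}\label{sec:T}

\subsection{Heuristics}

To first approximation, the ground state is $e^{-B}\Omega$, where $B$ lifts two fermions of opposite spin out of the Fermi balls. This state is annihilated by the operators $d+[d,B]$, which suggests a first completion of squares. It accounts for the leading behavior of the pair amplitude at distances $|u|\le\eps$, namely $A_{\up\dn}(u)\Psi\approx f(u)b_\dn^*b_\up^*\Psi$.

The amplitude that is left over has size $\eps$. Before it scatters, it is the sum of a constant $\zeta\Psi$ and of a term linear in $u$. By (\ref{eq:scat}), the scattering of these two waves should cost $8\pi a\|\zeta\|_\Psi^2+e_p$, which is of order $\eps^3$. The second completion of squares will prove this. The term $8\pi a\|\zeta\|_\Psi^2$ also contains a multiple of $\eps n$, which cancels the mean field energy of the holes. We need this cancellation, because the energy controls $n$ only up to $\eps^{3/2}$.

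\subsection{Definition and basic bounds}

We abbreviate $b_{x\sigma}^t=b_{x\sigma}(e^{-t\omega})$ and $c_{x\sigma}^t=c_{x\sigma}(e^{-t\omega})$. Let $\eta^t_z=b^{t*}_{z\dn}b^{t*}_{z\up}$ and $\eta=\eta^0$.

\begin{definition}
We set:
\begin{equation}\label{eq:B}
B=\int_0^\infty dt\int dz\,du\,g(u)\,c^{t*}_{x\up}c^{t*}_{y\dn}\eta^t_z\;,\qquad T_{z\alpha}(\lambda)=[d_{z\alpha}(\lambda),B]\;,\qquad\tilde d=d+T\;,
\end{equation}
\[
S=\sum_\alpha\|\tilde d_\alpha(\omega^{1/2})\|_\Psi^2\;,\qquad S_K=\sum_\alpha\|\tilde d_\alpha(\omega^{1/2}\mathbf 1_{|k|\le8K})\|_\Psi^2\;.
\]
For two fields $d_1,d_2$, we set $\psi(d_2,d_1)=\{d_2,[d_1,B]\}=-\psi(d_1,d_2)$.
\end{definition}

With $T_1=[d_1,B]$, the definition gives:
\begin{equation}\label{eq:pairid}
d_2d_1+\psi(d_2,d_1)=d_2\tilde d_1+T_1d_2\;.
\end{equation}
Let $n_>$ be the part of $n$ that comes from $|k|>K-2$.

\begin{lemma}\label{lem:T}
For $\kappa\ge2$, we have $\|T_{c\sigma}(\vartheta_\kappa)\|\le C\eps\kappa^{-1/2}$. Also $\|T_{c\sigma}\|\le C\eps$, $\|T_{b\sigma}\|_\Psi\le C\eps$, and:
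\begin{equation}\label{eq:n}
n_>\le2S+C\eps^2/K\;,\qquad n\le C\eps^{3/2}+2\eps^{-3/2}S_K+2S\;.
\end{equation}
\end{lemma}
\begin{proof}
We have $T_\alpha(\lambda)=\pm\int dt\,du\,g(u)\,(\lambda e^{-t\omega})\star M^*$, where $M$ consists of lines $e^{-t\omega}$ of the three types other than $\alpha$. By (\ref{eq:L1}), $\|T_{c\sigma}(\vartheta_\kappa)\|\le C\eps\int e^{-\kappa^2t/2}m_c\,dt\le C\eps\kappa^{-1/2}$. Next, we claim that:
\begin{equation}\label{eq:Tgen}
\|T_{z\alpha}(\lambda)\Xi\|\le C\eps\,[\Xi]_\alpha\int_0^\infty\|\lambda e^{-t\omega}\|_2\,m_b(t)m_c(t)\,dt\;,
\end{equation}
where $[\Xi]_{c\sigma}=\|\Xi\|$ and $[\Xi]_{b\sigma}=\|\Xi\|+\sup_{x,\sigma',t}\|c^t_{x\sigma'}\Xi\|$. We apply Lemma \ref{lem:mon}(b). In (\ref{eq:wick}) we take the supremum norm on a contracted particle line, if there is one, and otherwise on a hole line. The two other lines then contribute at most $Cm_bm_c$ to the norm. The only exception occurs when $\alpha$ is a hole type and both particle lines are uncontracted. In that case we use $\|c^tc^t\Xi\|\le C\min(m_c,m_c^2)[\Xi]_\alpha\le Cm_bm_c[\Xi]_\alpha$. This proves (\ref{eq:Tgen}).

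The bound (\ref{eq:Tgen}) controls $\|T_{c\sigma}(1-\vartheta_2)\|$ and, as $n\le C$, also $\|T_{b\sigma}\|_\Psi$. To get (\ref{eq:n}), write $d=\tilde d-T$. For $n_>$, use the line $\vartheta_{K/4}$. For $n$, first remove the modes with $\omega\le\eps^{3/2}$, which contribute at most $C\eps^{3/2}$.
\end{proof}

\begin{lemma}[Slow pairs]\label{lem:pair}
If $d_1,d_2$ are slow, then $\psi(d_2,d_1)$ has degree $2$ and weight $C_K\eps$, and:
\begin{equation}\label{eq:pair}
\|d_2d_1+\psi(d_2,d_1)\|_\Psi\le C_K\big(\sqrt{\ell S_K}+\eps\sqrt n\big)\;.
\end{equation}
\end{lemma}
\begin{proof}
At time $t$, the two contractions give a multiplier bounded by $C_Km_b^2$, and the remaining monomial has $|M|\le Cm_c$. This proves the bound on the weight.

Let $X(\lambda_1,\lambda_2)$ be the operator in (\ref{eq:pair}), as a function of the two lines, and let $\lambda^t=\lambda e^{-t\omega}$. By bilinearity:
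\[
X(\lambda_1,\lambda_2)=\int_0^\infty\big[X(\omega\lambda_1^t,\lambda_2^t)+X(\lambda_1^t,\omega\lambda_2^t)\big]dt\;.
\]
By antisymmetry it is enough to bound the first term, to which we apply (\ref{eq:pairid}). The Cauchy--Schwarz inequality gives:
\[
\int\|\lambda_2^t\|_2\,\|\tilde d(\omega\lambda_1^t)\|_\Psi\,dt\le C_K\ell^{1/2}\Big(\int\|\tilde d(\omega\lambda_1^t)\|_\Psi^2\,dt\Big)^{1/2}\le C_K\sqrt{\ell S_K}\;.
\]
For $\Xi=d(\lambda_2^t)\Psi$ we have $[\Xi]_\alpha\le C_K\sqrt n$, because $c$ anticommutes with the bounded operator $d(\lambda_2^t)$. By (\ref{eq:Tgen}), the term $T_1d_2$ contributes at most
\[
C_K\eps\sqrt n\iint(1+t+s)^{-3/2}m_b(s)m_c(s)\,dt\,ds\le C_K\eps\sqrt n\;.\qedhere
\]
\end{proof}

We now turn to pairs of particles without a cutoff. For $k=P/2+p$ and $k'=P/2-p$, let $Q=\mathbf 1(|k|>k_\up,|k'|>k_\dn)$ and $E=\omega(k)+\omega(k')$. We only need $|P|\le2$. In that case:
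\begin{equation}\label{eq:QE}
Q=1\ \text{ for }|p|>2\;,\qquad E=2p^2+O(1)\;.
\end{equation}
Let $\sg_{\up\dn}=1=-\sg_{\dn\up}$ and $\sg_{\sigma\sigma}=0$. The operator $\psi_{\sigma\sigma'}(u):=\psi(c_{y\sigma'},c_{x\sigma})$ vanishes for equal spins, and:
\[
\psi_{\up\dn}(u)=-\psi_{\dn\up}(-u)=\int_0^\infty\Gamma_{t,u}\star\eta^t\,dt\;,\qquad\Gamma_{t,u}(P)=\int_p\hat g(p)e^{ip\cdot u}Qe^{-tE}\;.
\]
Since $\varphi=\int_0^\infty e^{2t\Delta}g\,dt$, we have $\varphi(u)\eta-\psi_{\up\dn}(u)=\int_0^\infty\xi_{t,u}\,dt$, with $\xi_{t,u}=(e^{2t\Delta}g)(u)\eta-\Gamma_{t,u}\star\eta^t$. We define $\xi=\int_{\eps^2}^\infty\xi_{t,0}\,dt$.

\begin{lemma}\label{lem:xi}
The operator $\xi$ has degree $2$ and weight $C\eps$, and $\|\xi\|\le C$. For $|u|\le\eps$ we have $\|\sg\varphi(u)\eta-\psi(u)-\sg\xi\|_\Psi\le C\ell\eps^2$.
\end{lemma}
\begin{proof}
We have $|\Gamma_{t,u}|\le C\eps m_c^2$ and $|e^{2t\Delta}g|\le C\eps t^{-3/2}$. The operators $\eta^t$ and $\eta^t-\eta$ have weights $Cm_b$ and $Ct$. For $t\le1$, (\ref{eq:QE}) gives $|Qe^{-tE}-e^{-2tp^2}|\le C(\mathbf 1_{|p|\le2}+te^{-2tp^2})$. It follows that $\xi_{t,u}$ has weight $C\eps t^{-1/2}(1+t)^{-1}$.

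For $\xi_{t,u}-\xi_{t,0}$, the factor $|e^{ip\cdot u}-1|\le\eps|p|$ improves this weight by $C\eps(1+t^{-1/2})$. Integrating over $t$ and using Lemma \ref{lem:mon}(a), we get the first and the last claim. Finally, the $L^1$ bound in (\ref{eq:wick}) gives $\|\xi_{t,0}\|\le C\eps t^{-3/2}$, hence $\|\xi\|\le C$.
\end{proof}

With $c^<=c(\mathbf 1_{|k|\le K})$, the two waves mentioned in the heuristics are:
\begin{equation}\label{eq:zeta}
\zeta_z=b^*_{z\dn}c^<_{z\up}+c^<_{z\dn}b^*_{z\up}+\xi_z\;,\qquad\eta'_{\sigma\sigma'}=\nabla_u(b^*_{y\sigma'}b^*_{x\sigma})\big|_{u=0}\;.
\end{equation}
The mean of $|q-q'|^2/4$ over two Fermi balls is $\frac3{20}(k_\sigma^2+k_{\sigma'}^2)$, and for equal spins the exchange term doubles $\|\eta'\|_\Omega^2$. Therefore:
\begin{equation}\label{eq:ep}
4\pi a_p^3\sum_{\sigma,\sigma'}\|\eta'_{\sigma\sigma'}\|_\Omega^2=e_p\;.
\end{equation}
The leftover amplitude is $\cR=A-\sg f\eta$. We shall use it in the form:
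\begin{equation}\label{eq:R}
\cR_{\sigma\sigma'}=\big[b^*_{y\sigma'}b^*_{x\sigma}-\sg\eta\big]+\big[\sg\varphi\eta-\psi\big]+\big[b^*_{y\sigma'}c_{x\sigma}+c_{y\sigma'}b^*_{x\sigma}\big]+\big[c_{y\sigma'}c_{x\sigma}+\psi\big]\;.
\end{equation}
By Taylor's formula and Lemma \ref{lem:xi}, for $|u|\le\eps$ the first two brackets add up to $u\cdot\eta'+\sg\xi$, with an error $O(\ell\eps^2)$ in $\|\cdot\|_\Psi$.

\section{The energy of admissible states}\label{sec:id}

Let $\gamma=\int g\varphi$ and $\mathcal D=L^{-3}\langle B\Omega,\mathbb H_0B\Omega\rangle$.

\begin{proposition}\label{prp:TT}
We have $\sum_\alpha\|T_\alpha(\omega^{1/2})\|_\Psi^2=\mathcal D+\gamma(\|\eta\|_\Psi^2-\rho_\up\rho_\dn)+O(\eps^2n)$.
\end{proposition}
\begin{proof}
Insert (\ref{eq:B}) twice, with times $t$ and $s$, and put $\tau=t+s$. The two copies are joined by the line $\omega e^{-\tau\omega}$ of type $\alpha$. Wick's theorem produces further contractions $e^{-\tau\omega}$. Let $I\ni\alpha$ be the set of joined types.

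The terms with $|I|=4$ add up to $\mathcal D$. In any other term, we let one uncontracted line of each copy act on $\Psi$, choosing a particle line if possible. The term is then bounded by $C\eps^2n\iint\mu_I(\tau)r_I(t)r_I(s)\,dt\,ds$. Here $\mu_I$ is the bound (\ref{eq:wick}) on the multiplier, and $r_I$ is the product of the $L^2$ norms of the remaining lines.

\smallskip
\noindent\underline{The region $\tau\ge1$.} Here $\mu_I\le C\tau^{-|I|}$. For $|I|\le2$ we have $r_I\le Cm_cm_b^{2-|I|}$. Since $\tau^{-1}\le Cm_b(t)m_b(s)$, the integral is at most $C(\int m_b^2m_c)^2$. For $|I|=3$ we have $r_I=1$, and the integral is again finite.

\smallskip
\noindent\underline{The region $\tau\le1$.} The following three cases are integrable.
\begin{itemize}
\item $I$ contains no particle type. Then $\mu_I\le C$ and $r_I(t)\le Ct^{-3/4}$.
\item $I$ contains one particle type. Then $\mu_I\le C\tau^{-1}$ and $r_I\le C$.
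\item $I$ contains both particle types and $\alpha$ is a hole type. Then $\mu_I\le C\tau^{-3/2}$ and $r_I\le C$.
\end{itemize}
In the remaining terms, $I$ contains both particle types and $\alpha$ is one of them. Undoing the normal ordering of the holes, we find that their sum is:
\[
\iint_{\tau\le1}\big[\langle\eta^t,\Pi_\tau\star\eta^s\rangle_\Psi-\langle\eta^t,\Pi_\tau\star\eta^s\rangle_\Omega\big]dt\,ds\;,\qquad\Pi_\tau(P)=\int_p\hat g(p)^2QEe^{-\tau E}\;.
\]
We have $|\Pi_\tau|\le C\eps^2\tau^{-5/2}$. By Lemma \ref{lem:mon}(a), replacing $\eta^t$ and $\eta^s$ by $\eta$ costs $C\eps^2n\iint_{\tau\le1}\tau^{-3/2}\le C\eps^2n$. By (\ref{eq:QE}):
\[
\iint_{\tau\le1}\Pi_\tau\,dt\,ds=\int_p\hat g^2Q\,\frac{1-(1+E)e^{-E}}E=\int_p\frac{\hat g^2}{2p^2}+O(\eps^2)=\gamma+O(\eps^2)\;.
\]
One more application of Lemma \ref{lem:mon}(a) gives the claim.
\end{proof}

We collect the errors in the quantity:
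\begin{equation}\label{eq:E}
\cE=\eps^{13/4}+\eps^{7/4}n+\eps^{1/8}S_K+\eps S\;.
\end{equation}
With $\nu=\sqrt n+\eps$, each of $\ell\eps^2\nu^2$, $\ell\eps\nu\sqrt{S_K}$ and $\ell\eps S_K$ is $O(\cE)$. By (\ref{eq:n}), $\eps n_>\le2\cE+C\eps^3/K$.

\begin{proposition}[Energy formula]\label{prp:id}
For every admissible $\Psi$:
\begin{equation}\label{eq:id}
L^{-3}\langle\Psi,H\Psi\rangle=e_*+\big[S+(\cR,V\cR)_\Psi-8\pi a\|\zeta\|_\Psi^2-e_p\big]+O(\eps^3K^{-1/2})+O_K(\cE)\;.
\end{equation}
\end{proposition}
\begin{proof}
\noindent\underline{The first squares.} We have $\sum_{k,\alpha}\omega\hat d^*_{k\alpha}[\hat d_{k\alpha},B]=[\mathbb H_0,B]=\int dz\,du\,g\,c^*_{x\up}c^*_{y\dn}\eta_z$. Hence:
\[
S=L^{-3}\langle\Psi,\mathbb H_0\Psi\rangle+2\re\int g\,\langle\eta,c_{y\dn}c_{x\up}\rangle_\Psi\,du+\sum_\alpha\|T_\alpha(\omega^{1/2})\|_\Psi^2\;.
\]
Since $\int Vf^2=8\pi a-\gamma$, we also have:
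\[
(A,VA)_\Psi=(\cR,V\cR)_\Psi+2\re\int g\,\langle\eta,A_{\up\dn}\rangle_\Psi\,du-(8\pi a-\gamma)\|\eta\|_\Psi^2\;.
\]
As $g$ is even, Taylor's formula shows that $\int g\,b^*_{y\dn}b^*_{x\up}du-8\pi a\eta$ has weight $C\eps^3$. We combine these facts with (\ref{eq:H}), Proposition \ref{prp:TT} and Lemma \ref{lem:mon}(a). The terms $\gamma\|\eta\|_\Psi^2$ cancel, and we obtain:
\begin{equation}\label{eq:id0}
L^{-3}\langle\Psi,H\Psi\rangle=\frac35\sum_\sigma\rho_\sigma k_\sigma^2+e_\Omega+S+(\cR,V\cR)_\Psi+8\pi a(\|\eta\|_\Psi^2-\rho_\up\rho_\dn)+Q_3+O(\eps^2n)\;,
\end{equation}
where, with $q,q'$ in the two Fermi balls and $p_0=(q-q')/2$:
\begin{equation}\label{eq:eO}
e_\Omega=\int_q\int_{q'}\big[2\hat g(p_0)-8\pi a+\gamma\big]-\mathcal D\;,\qquad Q_3=2\re\int g\,\langle\eta,b^*_{y\dn}c_{x\up}+c_{y\dn}b^*_{x\up}\rangle_\Psi\,du\;.
\end{equation}
By Lemma \ref{lem:vac}(b), $e_\Omega=8\pi a\rho_\up\rho_\dn+(8\pi a)^2\cF_2+e_r+O(\eps^4)$.

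\smallskip
\noindent\underline{Bound for $Q_3$.} By symmetry it suffices to consider the first summand. Since $\eta$ carries momenta $|P|\le2$, we can restrict $c_{x\up}$ to $|k|\le3$. Normal ordering and (\ref{eq:anom}) give:
\[
\langle\eta,b^*_{y\dn}c_{x\up}\rangle_\Psi=-\langle b_{y\dn}\Psi,b_{z\dn}\,b_{z\up}c_{x\up}\Psi\rangle\;.
\]
By Lemma \ref{lem:pair}, replacing $b_{z\up}c_{x\up}$ by $-\psi_0$, where $\psi_0=\psi(b_{z\up},c_{x\up})$, changes $Q_3$ by $O_K(\cE)$. The operator $\psi_0$ has the form $b_\dn^*c_\dn^*$, and (\ref{eq:wick}) gives $\|\psi_0\|\le C\eps\int m_b^3m_c\le C\eps$. Now write $b_{z\dn}\psi_0=\psi_0b_{z\dn}+[b_{z\dn},\psi_0]$. The first term contributes $O(\eps^2n)$ to $Q_3$. The second is linear in $c_\dn^*$, so it contributes zero by (\ref{eq:anom}). Thus $Q_3=O_K(\cE)$.

\smallskip
\noindent\underline{The term of order $a^3$.} With all fields at the same point:
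\begin{align*}
\|\eta\|_\Psi^2-\rho_\up\rho_\dn&=-\rho_\dn\|b_\up\|_\Psi^2-\rho_\up\|b_\dn\|_\Psi^2+\|b_\up b_\dn\|_\Psi^2\;,\\
\|\zeta\|_\Psi^2&=\rho_\dn\|c_\up^<\|_\Psi^2+\rho_\up\|c_\dn^<\|_\Psi^2-\|b_\dn c_\up^<\|_\Psi^2-\|b_\up c_\dn^<\|_\Psi^2\\
&\quad+2\re\langle b_\up c_\up^<,b_\dn c_\dn^<\rangle_\Psi+\|\xi\|_\Psi^2+2\re\langle\xi,b_\dn^*c_\up^<+c_\dn^<b_\up^*\rangle_\Psi\;.
\end{align*}
We add these two identities. Because $\|b_\sigma\|_\Psi=\|c_\sigma\|_\Psi$, the quadratic terms cancel up to $O(n_>)$. In the last term we commute $\xi^*$ to the right. The commutator has zero expectation by (\ref{eq:anom}). The rest is at most $C_K\sqrt n\,\|\xi^*\|_\Psi\le C_K\eps n$.

In the other quartic terms, we replace each pair of annihilation operators by the corresponding $-\psi$, using Lemma \ref{lem:pair}. Then we replace $\Psi$ by $\Omega$, here and in $\|\xi\|_\Psi^2$, using Lemma \ref{lem:mon}(a). After multiplication by $8\pi a$, all these errors are $O_K(\cE)$. In $\Omega$ the mixed term vanishes, since its two operators $\psi$ create excitations of different spin. The four squared norms are given by Lemma \ref{lem:vac}(a). Altogether:
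\[
8\pi a\big(\|\eta\|_\Psi^2-\rho_\up\rho_\dn+\|\zeta\|_\Psi^2\big)=(8\pi a)^3\cF_3+O(\eps^3K^{-1/2})+O_K(\cE)\;.
\]
Inserting this in (\ref{eq:id0}) proves (\ref{eq:id}).
\end{proof}

\section{Lower bound on the ground state energy}\label{sec:low}

We now show that the bracket in (\ref{eq:id}) is nonnegative up to small errors.

\begin{proposition}[The second squares]\label{prp:sq}
For every admissible $\Psi$ there is $\tilde S\ge0$ such that:
\begin{gather}
S+(\cR,V\cR)_\Psi\ge\tilde S+8\pi a\|\zeta\|_\Psi^2+e_p-C\eps^3/K-C_K\cE\;,\label{eq:sq}\\
S_K\le2\tilde S+C_K\eps^2\nu^2\;,\qquad S\le2\tilde S+C_K\eps\nu^2\;.\label{eq:SS}
\end{gather}
\end{proposition}
\begin{proof}
Define the incoming wave, the scattered wave and its source by:
\[
\chi^0=\sg\zeta+u\cdot\eta'\;,\qquad\chi=\sg f(u)\zeta+h(u)\cdot\eta'\;,\qquad J=V\chi\;.
\]
The family $J$ involves only modes with $|k|\le K$, and it carries momenta $|P|\le K+1$. By (\ref{eq:sc}) and Lemma \ref{lem:xi}:
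\begin{equation}\label{eq:J}
(-2\Delta_u)^{-1}J=\chi^0-\chi\;,\qquad\int\|J\|_\Psi\,du\le C\eps\nu\;,\qquad\int\|J\|\,du\le C_K\eps\;.
\end{equation}
By (\ref{eq:sc}), (\ref{eq:ep}) and Lemma \ref{lem:mon}(a):
\begin{equation}\label{eq:Jchi}
(J,\chi^0)_\Psi=8\pi a\|\zeta\|_\Psi^2+e_p+O(\eps^3n)\le C\eps\nu^2\;.
\end{equation}
Since $V\ge0$:
\begin{equation}\label{eq:Vsq}
(\cR,V\cR)_\Psi\ge2\re(J,\cR)_\Psi-(J,\chi)_\Psi\;.
\end{equation}

\noindent\underline{Computation of $(J,\cR)_\Psi$.} We use (\ref{eq:R}), whose first two brackets are already known. In the third, only particles with $|k|\le K+2$ contribute. For these we can replace $x$ and $y$ by $z$, at a cost $C_K\eps^2\nu^2$. The part with $K<|k|\le K+2$ carries momenta $|P|>K-1$. It therefore pairs only with the particles in $\zeta$ that have $|k|>K-2$, and it contributes $O(\eps n_>)$.

In the fourth bracket, we split the line of $c_{x\sigma}$ into $1-\vartheta_{3K}$ and $\vartheta_{3K}$. In the first piece, momentum conservation allows us to take $c_{y\sigma'}$ slow. By Lemma \ref{lem:pair} and (\ref{eq:J}), this piece contributes $O_K(\cE)$. To the second piece we apply (\ref{eq:pairid}); the term $T(\vartheta_{3K})c$ contributes $O(\eps^2\nu^2)$ by Lemma \ref{lem:T}. Hence:
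\begin{equation}\label{eq:JR}
(J,\cR)_\Psi=(J,\chi^0)_\Psi+\big(J,c_{y\sigma'}\tilde c_{x\sigma}(\vartheta_{3K})\big)_\Psi+O(\eps^3/K)+O_K(\cE)\;.
\end{equation}

\noindent\underline{The kinetic square.} Let $\tilde d_{k\alpha}=\hat d_{k\alpha}+[\hat d_{k\alpha},B]$. Set $\Theta_{k,b\sigma}=0$ and:
\[
\Theta_{k,c\sigma}=\frac{\vartheta_{3K}(k)}{2\omega(k)L^{3/2}}\sum_{\sigma'}\int dz\,du\,e^{-ik\cdot x}c^*_{y\sigma'}J_{\sigma\sigma'}(z,u)\;.
\]
We define:
\[
\tilde S=\sum_\alpha\int_k\omega\|(\tilde d_{k\alpha}+\Theta_{k\alpha})\Psi\|^2\;,\qquad S_\Theta=\sum_\alpha\int_k\omega\|\Theta_{k\alpha}\Psi\|^2\;.
\]
Expanding the square gives the identity:
\begin{equation}\label{eq:Ksq}
S+2\re\big(J,c_{y\sigma'}\tilde c_{x\sigma}(\vartheta_{3K})\big)_\Psi=\tilde S-S_\Theta\;.
\end{equation}

The particle created by $c_y^*$ in $\Theta$ has momentum at least $2K-1$. We may thus restrict this field to momenta larger than $K$, after which it commutes with $J$ and $J^*$. In $S_\Theta$, we put the two fields of this kind in normal order. The normal ordered term is bounded by:
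\[
C\,\|(\vartheta_{3K}^2/\omega)^\vee\|_{L^1}\Big(\int\|J\|\,du\Big)^2n\le C_K\eps^2n\;,
\]
where we integrated (\ref{eq:L1}) over $t$. Let $\hat J_P(p)$ be the Fourier transform of $J_P$ in $u$. The contraction equals:
\[
\frac14\sum_{\sigma,\sigma'}\sum_P\int_p\frac{\vartheta_{3K}^2}{\omega}(p+P/2)\,\|\hat J_{\sigma\sigma',P}(p)\Psi\|^2\;.
\]
If we replace the fraction by $p^{-2}$, this becomes $(J,(-2\Delta_u)^{-1}J)_\Psi=(J,\chi^0-\chi)_\Psi\le C\eps\nu^2$. The fraction differs from $p^{-2}$ by at most $C_Kp^{-2}(1+|p|)^{-1}$. The region $|p|>1/\eps$ therefore gives an error $C_K\eps^2\nu^2$. For $|p|\le1/\eps$ we use $\sum_P\|\hat J_P(p)\Psi\|^2\le C\eps^2\nu^2$, which follows from (\ref{eq:J}). We conclude that:
\begin{equation}\label{eq:STheta}
S_\Theta=(J,\chi^0-\chi)_\Psi+O_K(\ell\eps^2\nu^2)\;.
\end{equation}

Equations (\ref{eq:Jchi})--(\ref{eq:STheta}) imply (\ref{eq:sq}) and the second bound in (\ref{eq:SS}). For $|k|\le8K$, the field $c_y^*$ in $\Theta_k$ can be restricted to momenta at most $10K$, and is then bounded by $C_K$. By Plancherel's identity and (\ref{eq:J}), these $k$ contribute at most $C_K\eps^2\nu^2$ to $S_\Theta$. This gives the first bound in (\ref{eq:SS}).
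\end{proof}

\noindent{\bf Conclusion: proof of the lower bound.} For bounded $V$, we can choose an admissible ground state $\Psi$. By (\ref{eq:n}) and (\ref{eq:SS}):
\[
n\le C\eps^{3/2}+C\eps^{-3/2}\tilde S+C_K\eps^{1/2}\nu^2\;.
\]
For small $\eps$ the last term can be absorbed. It follows that $\cE\le C_K(\eps^{13/4}+\eps^{1/8}\tilde S)$. Propositions \ref{prp:id} and \ref{prp:sq} then give, for $\eps$ below a threshold that depends only on $K$:
\begin{equation}\label{eq:lower}
e\ge e_*-C\eps^3K^{-1/2}-C_K\eps^{13/4}\;.
\end{equation}
For general $V$, we apply (\ref{eq:lower}) to $\min(V,j)\le V$ and let $j\to\infty$ at fixed $\eps$. The constants do not depend on $j$, and $e_*$ converges by Lemma \ref{lem:approx}(a). So (\ref{eq:lower}) holds for $V$. We conclude by letting $\eps\to0$ and then $K\to\infty$.

\section{Upper bound on the ground state energy}\label{sec:up}

In Sections \ref{sec:trial} and \ref{sec:trialen}, $V$ is the rescaled version of a fixed smooth potential. General potentials are treated in Section \ref{sec:thin}. To prove uniformity in the polarization, it is enough to work along a sequence $\eps\to0$ on which $(k_\up,k_\dn)$ converges.

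Fix $\theta\in(0,1)$ and let $K=8\theta^{-2}$. Constants implied by $\lesssim$ and $o(\cdot)$ may depend on $\theta$ and on the smooth potential. The constant $C_V$ depends only on the latter.

\subsection{The trial state}\label{sec:trial}

Finite sums of products of continuous compactly supported functions are dense in $L^2$. By Lemma \ref{lem:vac}(a), we can therefore find $T^0_\sigma$ and $\xi^0$ such that, for small $\eps$:
\begin{equation}\label{eq:T0}
\|T_{c\sigma}-T_\sigma^0\|_\Omega+\|\xi-\xi^0\|_\Omega\le\theta\eps\;.
\end{equation}
Each of them is $8\pi a$ times a finite sum of adjoints of monomials. Their lines have the same types as those of $T_{c\sigma}$ or $\xi$, and are continuous, compactly supported and independent of $\eps$ and $L$. We put:
\[
Z=\xi^0-b_\dn^*T_\up^0+b_\up^*T_\dn^0\;.
\]
This operator will stand in for $\zeta$. It satisfies $\|Z\|_\Omega\le C\eps$.

Next, choose a real radial function $\phi_0$ and a vector field $\phi$, equal to $u$ times a real radial function, such that:
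\begin{equation}\label{eq:phi}
\int\big(2|\nabla\phi_0|^2+V(1-\phi_0)^2\big)\le8\pi a+\theta\eps\;,\qquad\int\big(2|\nabla\phi_i|^2+V(u_i-\phi_i)^2\big)\le8\pi a_p^3+\theta\eps^3\;.
\end{equation}
By density in $\dot H^1$, we can take $\phi_0(\eps\,\cdot)$ and $\eps^{-1}\phi(\eps\,\cdot)$ independent of $\eps$, with Fourier transforms in $C_c^\infty(\mathbb R^3\setminus\{0\})$. We define:
\begin{gather*}
\Upsilon=\sg\phi_0(u)Z+\phi(u)\cdot\eta'\;,\qquad B'=\frac12\sum_{\sigma,\sigma'}\int dz\,du\,c^*_{x\sigma}c^*_{y\sigma'}\Upsilon_{\sigma\sigma'}(z,u)\;,\\
G=B+B'\;,\qquad U_s=e^{s(G^*-G)}\;,\qquad\Phi_s=U_s\Omega\;,\qquad\Phi=\Phi_1\;.
\end{gather*}
Let $T'$ and $\psi'$ be defined like $T$ and $\psi$, with $B'$ in place of $B$. We need two remarks on the structure of $G$.

\smallskip
\noindent\underline{Structure of $B$.} As $V$ is smooth, we can write $g=\sum_{j\ge0}g_j$, where $\hat g_j$ is supported in $|p|\le2^j/\eps$ and $\|g_j\|_{L^1}\lesssim\eps2^{-jm}$ for every fixed $m$. In the part of $B$ built from $g_j$, the particle lines can be restricted to $|k|\le2^{j+1}/\eps$. All the bounds below are polynomial in this cutoff, so they can be summed over $j$. We therefore state them for a cutoff of order $1/\eps$. With such a cutoff, $t$ can be replaced by $t+\eps^2$ in (\ref{eq:lines}).

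\smallskip
\noindent\underline{Structure of $B'$.} This operator is a superposition of terms $\int M_z^*dz$, of degree $4$ or $6$, whose coefficients have total mass $\lesssim\eps^4$. Two lines of $M$ are \emph{fast}: they have momenta of order $1/\eps$, and $\|\lambda\|_p\lesssim\eps^{-3/p}$. The other lines are bounded and supported on bounded momenta.

\smallskip
In particular, at fixed $L$ the operators $G$ and $G^*$ are bounded on every Sobolev space. They conserve momentum and particle numbers. So the states $\Phi_s$ are smooth and admissible.

Let $\lambda\in\{1,\omega^{1/2}\}$. In the weights of $T_\alpha(\lambda)$ and $\psi(u)$, the time integrands are $\lesssim\eps(t+\eps^2)^{-3/2}$ for $t\le1$, and $\lesssim\eps t^{-1}e^{-\eps^2t/2}$ for $t\ge1$. In those of $T'_\alpha(\lambda)$ and $\psi'(u)$, the two fast lines together cost at most $\eps^{-3}$. Hence:
\begin{equation}\label{eq:weights}
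T_\alpha(\lambda),\ \psi(u)\ \text{ have weight }\lesssim1\;;\qquad T'_\alpha(\lambda),\ \psi'(u),\ Z\ \text{ have weight }\lesssim\eps\;.
\end{equation}
In the same way, Lemma \ref{lem:mon}(b) gives $\|T'_\alpha\|\lesssim\eps$.

\begin{lemma}[Bounds on interpolating states]\label{lem:prop}
Let $0\le s\le1$. The state $\Phi_s$ has $n\lesssim\eps^2$. If $Y$ has weight $\wt$ and degree at most $5$, then $\|U_s^*Y\Phi_s-Y\Omega\|\lesssim\wt\ell\eps$. If the degree is at most $3$, this bound improves to $\wt\ell\eps^2$.
\end{lemma}
\begin{proof}
Duhamel's formula gives:
\begin{equation}\label{eq:duh}
U_s^*d_\alpha(\lambda)\Phi_s=-\int_0^sU_{s'}^*(T_\alpha+T'_\alpha)(\lambda)\Phi_{s'}\,ds'\;.
\end{equation}
Together with Lemma \ref{lem:T}, this proves $n\lesssim\eps^2$.

Since $Y$ commutes with $G$, for the other claims it suffices to bound $\|[M^*,G^*]\|_{\Phi_s}$. This commutator consists of the Wick terms with at least one contraction. In each of them, we take one contraction in the supremum norm. We let one uncontracted line of $G^*$ act on $\Phi_s$, if there is one. All other lines are estimated in $L^2$, using $\|\lambda\lambda'\|_1\le\|\lambda\|_2\|\lambda'\|_2$. The lines of $M$ then contribute at most $|M|$.

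We can always arrange that one of the distinguished lines of $G^*$ is a particle line of $B^*$, or a fast line of $B'^*$. The lines of $B^*$ then contribute $\lesssim\eps\int m_bm_ce^{-\eps^2t/2}dt\lesssim\ell\eps$. Those of $B'^*$ contribute $\lesssim\eps^{4-3/2}$. If $M$ has degree at most $3$, an uncontracted line of $G^*$ always exists, and it gives the further factor $\sqrt n\lesssim\eps$.
\end{proof}

\subsection{The energy of the trial state}\label{sec:trialen}

\begin{proposition}\label{prp:up}
The state $\Phi$ satisfies:
\begin{itemize}
\item[(i)] $L^{-3}\langle\Phi,H\Phi\rangle\le e_*+C_V\theta\eps^3+o(\eps^3)$;
\item[(ii)] $\|A_{\sigma\sigma'}(u)\|_\Phi\le f(u)+o(1)$, uniformly for $|u|\le\eps$;
\item[(iii)] $\|a_{x_1}a_{x_2}a_{x_3}\Phi\|+\eps\|\nabla a_{x_1}a_{x_2}a_{x_3}\Phi\|\lesssim1$, for all positions and spins.
\end{itemize}
\end{proposition}
\begin{proof}
Write $U=U_1$, and let $\approx$ denote equality up to a vector of norm $\lesssim\ell\eps^2$. By (\ref{eq:weights}), (\ref{eq:duh}) and Lemma \ref{lem:prop}, for $\lambda\in\{1,\omega^{1/2}\}$:
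\begin{equation}\label{eq:tr1}
U^*d_\alpha(\lambda)\Phi\approx-(T_\alpha+T'_\alpha)(\lambda)\Omega\;,\qquad U^*\tilde d_\alpha(\lambda)\Phi\approx-T'_\alpha(\lambda)\Omega\;.
\end{equation}
Next, $[c_yc_x,G]=\psi+\psi'-(T+T')_xc_y+(T+T')_yc_x$. Applied to $\Phi_s$, the last two terms have norm $\lesssim\eps^2$, by Lemma \ref{lem:T}. Duhamel's formula and Lemma \ref{lem:prop} therefore give:
\begin{equation}\label{eq:tr2}
U^*(c_yc_x+\psi)\Phi\approx-\psi'\Omega\approx-\Upsilon\Omega\;.
\end{equation}
For the last step, note that contracting both fast lines of $B'$ gives $\Upsilon$. The other terms of $\psi'$ contract one fast line and a particle line of $Z$, and have norm $\lesssim\eps^{4-3/2}$ on $\Omega$.

The fast modes differ from those in $\Upsilon$, so $L^{-3}\|B'\Omega\|^2=(\Upsilon,\Upsilon)_\Omega\lesssim\eps^5$. In particular $\|T'_\alpha\|_\Omega\lesssim\eps^{5/2}$. On $B'\Omega$ we have $\mathbb H_0=2p^2$ up to a bounded term, where $p$ is the relative momentum of the fast pair. Since $\sum_\alpha\|T'_\alpha(\omega^{1/2})\|_\Omega^2=L^{-3}\langle B'\Omega,\mathbb H_0B'\Omega\rangle$, (\ref{eq:tr1}) yields:
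\begin{equation}\label{eq:Sup}
S=2(\nabla_u\Upsilon,\nabla_u\Upsilon)_\Omega+o(\eps^3)\lesssim\eps^3\;.
\end{equation}
It follows that $\cE=o(\eps^3)$.

By (\ref{eq:T0}), (\ref{eq:tr1}) and Lemma \ref{lem:prop}, both $\|c_\sigma+T_\sigma^0\|_\Phi$ and $\|\xi-\xi^0\|_\Phi$ are at most $\theta\eps+o(\eps)$. We make these substitutions in $\zeta$, using (\ref{eq:n}) to remove the cutoff $K$. We get:
\begin{equation}\label{eq:zup}
\|\zeta\|_\Phi=\|Z\|_\Omega+O(\theta\eps)+o(\eps)\;.
\end{equation}
We make the same substitutions in (\ref{eq:R}). As $b^*$ and $T^0$ carry bounded momenta, we may then replace $x$ and $y$ by $z$ in the third bracket. With (\ref{eq:tr2}), this gives, uniformly for $|u|\le\eps$:
\begin{equation}\label{eq:Rup}
U^*\cR\Phi=\big[\sg(1-\phi_0)Z+(u-\phi)\cdot\eta'\big]\Omega+O(\theta\eps)+o(\eps)\;.
\end{equation}
This implies (ii), because $\|\eta\|\le1$.

We now insert (\ref{eq:Sup}) and (\ref{eq:Rup}) in $S+(\cR,V\cR)_\Phi$. The cross terms between $Z$ and the three components of $\eta'$, and among these components, vanish by parity. Using $\int V\le C_V\eps$, (\ref{eq:phi}) and (\ref{eq:ep}), we find:
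\[
S+(\cR,V\cR)_\Phi\le8\pi a\|Z\|_\Omega^2+e_p+C_V\theta\eps^3+o(\eps^3)\;.
\]
Claim (i) follows from (\ref{eq:zup}) and Proposition \ref{prp:id}.

For (iii), it is enough to consider products of at most three fields $c$, since the $b^*$ are bounded and anticommute with them. The commutator of such a product with $G$ is a sum of terms in which some of the fields are contracted with $G$, while the others stand on the right. One contraction gives $T_c+T_c'$, of norm $\lesssim\eps$. For two or three contractions we use the $L^1$ bound in (\ref{eq:wick}). It gives norm $\lesssim\eps\int m_c(t+\eps^2)^2m_b(t)^2dt\lesssim1$ for $B$, and $\lesssim\eps$ for $B'$. Duhamel's formula and induction on the number of fields prove the first bound. By Bernstein's inequality, a gradient multiplies these norms by at most a constant times the cutoff $1/\eps$. This proves the second bound.
\end{proof}

\subsection{Random deletion of close pairs}\label{sec:thin}

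Let $V$ now be as in Theorem \ref{thm}, and let $\beta>0$. Let $W$ be the smooth potential from Lemma \ref{lem:approx}(b), with scattering solution $\tilde f\ge f$. We rescale with $3R$ in place of $R$, so that $W$ is supported in $|x|\le\eps$. We indicate the potential in $H_V,H_W$ and in $e_*(V),e_*(W)$. By that lemma and (\ref{eq:re}):
\begin{equation}\label{eq:WV}
e_*(W)\le e_*(V)+C\beta\eps^3\;,\qquad\int(\tilde f^2-f^2)\le\beta\eps^3\;.
\end{equation}
Let $\Phi$ be the state of Proposition \ref{prp:up} for $W$, and let $F=f/\tilde f$. Then $0\le F\le1$, $F=1$ for $|x|\ge\eps$, and $\int|\nabla F|^2\lesssim\eps$. Write $F_{ij}=F(x_i-x_j)$, $V_{ij}=V(x_i-x_j)$ and $F_i=\prod_{j\ne i}F_{ij}$.

Given the positions of the particles, mark each pair $\{i,j\}$ independently with probability $1-F_{ij}^2$. Delete every particle that belongs to a marked pair. The probability that the deleted set equals $\mathcal A$ is:
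\[
p_{\mathcal A}=\pi_{\mathcal A}\prod_{\{i,j\}\not\subset\mathcal A}F_{ij}^2\;,
\]
where $\pi_{\mathcal A}$ depends only on the positions of the particles in $\mathcal A$. For fixed values of these positions, $\sqrt{p_{\mathcal A}}\,\Phi$ is a fermionic wave function of the surviving particles. Since $\sum_{\mathcal A}p_{\mathcal A}=1$, these wave functions form a normalized mixed state on Fock space.

\smallskip
\noindent\underline{Energy of the mixed state.} For $i\notin\mathcal A$ we have $p_{\mathcal A}=F_i^2p^{(i)}_{\mathcal A}$, where $p^{(i)}$ is the law of the same experiment without particle $i$. This law does not depend on $x_i$, and it sums to one. Moreover, $i$ and $j$ both survive with probability at most $F_{ij}^2$. So the energy $\bar E$ of the mixed state for the potential $V$ satisfies:
\begin{equation}\label{eq:Ebar}
\bar E\le\sum_i\|\nabla_i(F_i\Phi)\|^2+\sum_{i<j}\langle\Phi,V_{ij}F_{ij}^2\Phi\rangle\;.
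\end{equation}
With $1_{ij}=\mathbf 1(|x_i-x_j|\le\eps)$, we have pointwise:
\begin{align*}
|\nabla_i(F_i\Phi)|^2&\le|\nabla_i\Phi|^2+\sum_{j\ne i}\big(|\nabla_i(F_{ij}\Phi)|^2-|\nabla_i\Phi|^2\big)\\
&\quad+4\sum_{j,l\ne i,\ j\ne l}1_{ij}1_{il}\big(|\nabla_i\Phi|^2+|\nabla F_{ij}|^2|\Phi|^2\big)\;.
\end{align*}
Indeed, let $m$ be the number of $j\neq i$ with $1_{ij}=1$. For $m\le1$ there is equality. For $m\ge2$, the left side is at most $2|\nabla_i\Phi|^2+2m\sum_j|\nabla F_{ij}|^2|\Phi|^2$, while the first sum is at least $-m|\nabla_i\Phi|^2$.

By Proposition \ref{prp:up}(iii), the second line contributes $\lesssim L^3\eps^4$ to (\ref{eq:Ebar}). In the pair terms we pass to center of mass and relative coordinates. The center of mass part is nonpositive, as $F\le1$. For the relative part, we apply (\ref{eq:gsr}) below to both $V$ and $W$. For smooth $v$, this gives:
\[
\int\big(2|\nabla(Fv)|^2+VF^2|v|^2-2|\nabla v|^2-W|v|^2\big)=-2\int(\tilde f^2-f^2)\,|\nabla(v/\tilde f)|^2\le0\;.
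\]
Both integrands vanish for $|u|>\eps$, so $v$ may be cut off outside this ball. We conclude that:
\begin{equation}\label{eq:Ebar2}
L^{-3}\bar E\le L^{-3}\langle\Phi,H_W\Phi\rangle+o(\eps^3)\le e_*(W)+C_W\theta\eps^3+o(\eps^3)\;.
\end{equation}

\noindent\underline{Density of the mixed state.} By Proposition \ref{prp:up}(ii) and (\ref{eq:WV}), the mean number of deleted particles per unit volume is at most:
\begin{equation}\label{eq:del}
\sum_{\sigma,\sigma'}\int(1-F^2)\|A_{\sigma\sigma'}(u)\|_\Phi^2\,du\le C\beta\eps^3+o(\eps^3)\;.
\end{equation}

\noindent{\bf Conclusion: proof of the upper bound.} Along a subsequence $L\to\infty$, the mean densities of the mixed state converge to some $\bar\rho_\sigma\le\rho_\sigma$. The limit (\ref{eq:TL}) exists along all sequences, hence it is uniform on compact sets of densities. By Jensen's inequality, $e(\bar\rho_\up,\bar\rho_\dn)$ is thus bounded by the right side of (\ref{eq:Ebar2}).

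Placing the particles in separated cells shows that $0\le e\le C$ on $[0,1]^2$, for small $\eps$. Convexity then gives $e(\rho_\up,\rho_\dn)\le e(\bar\rho_\up,\bar\rho_\dn)+C\sum_\sigma(\rho_\sigma-\bar\rho_\sigma)$. With (\ref{eq:WV}) and (\ref{eq:del}), we obtain:
\[
e(\rho_\up,\rho_\dn)\le e_*(V)+(C\beta+C_W\theta)\eps^3+o(\eps^3)\;.
\]
We let $\eps\to0$, then $\theta\to0$, and finally $\beta\to0$. Together with Section \ref{sec:low}, this proves Theorem \ref{thm}. \qed

\appendix

\section{Properties of the scattering equation}\label{app:scat}

Let $V$ be bounded and supported in $|x|\le R$. The minimizers in (\ref{eq:scat}) solve $2\Delta f=Vf$ and $2\Delta h=Vh$. The function $f$ is radial with $0<f\le1$, and $h$ is $x$ times a radial function. Testing the equations with $1-f$ and $x_i-h_i$ gives $\int Vf=8\pi a$ and $\int Vh_ix_j=8\pi a_p^3\delta_{ij}$.

For $|x|\ge R$, we have $f=1-a/|x|$ and $h=(1-a_p^3/|x|^3)x$. Comparison with hard spheres gives $a,a_p\le R$. Hence $|h_i|\le4Rf$ on the sphere $|x|=2R$. By the maximum principle the same holds inside, so that $\int V|h|\le CR^2$. This proves (\ref{eq:sc}).

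For general $V$, the variation $f\to f(1+t|v|^2)$ in (\ref{eq:scat}) gives, for $v\in C_c^\infty$:
\begin{equation}\label{eq:gsr}
\int\big(2|\nabla(fv)|^2+Vf^2|v|^2\big)=2\int f^2|\nabla v|^2\;.
\end{equation}

\begin{lemma}\label{lem:approx}
Let $V$ be as in Theorem \ref{thm}, with support in $|x|\le R$.

(a) The parameters $a$, $a_p$ and $a^2r_e$ of $V_j=\min(V,j)$ converge to those of $V$.

(b) For every $\beta>0$ there is a smooth radial $W\ge0$, supported in $|x|\le3R$, with the following properties. Its scattering solution satisfies $\tilde f\ge f$, with equality for $|x|\ge3R$; in particular, $W$ has scattering length $a$. Moreover, $\int(\tilde f^2-f^2)\le\beta R^3$ and $a_p(W)^3\le a_p^3+\beta R^3$.
\end{lemma}
\begin{proof}
(a) The minima in (\ref{eq:scat}) for $V_j$ increase with $j$ and are bounded by those for $V$. So $1-f^{(j)}$ and $x-h^{(j)}$ are bounded in $\dot H^1$. By lower semicontinuity and monotone convergence, every weak limit point minimizes the functional for $V$, and the minima converge. By the maximum principle, $f^{(j)}$ decreases to $f$. This gives the convergence of (\ref{eq:re}), and it shows that $f$ is subharmonic.

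(b) Let $\mu_s(x)=s^{-3}\mu_1(x/s)$, where $\mu_1$ is a smooth radial probability density that is positive exactly on the open unit ball. For $0<\delta<1$, set:
\[
\tilde f=f*\big((1-\delta)\mu_{\delta R}+\delta\mu_{2R}\big)\;,\qquad W=2\Delta\tilde f/\tilde f\;.
\]
The function $\tilde f$ is smooth, subharmonic and strictly positive. By the mean value property, $\tilde f\ge f$, with equality for $|x|\ge3R$. Also, $\tilde f\to f$ boundedly and almost everywhere as $\delta\to0$. It remains to bound $a_p(W)$.

Consider any bounded potential supported in $|x|\le3R$, with scattering solution $f'$ and scattering length $a'$. As a trial function for its $p$-wave problem, take $f'v$ for $|x|\le3R$, where $v=cx_1$ on the boundary, and extend its difference from $x_1$ harmonically. Integration by parts shows that the functional equals
\[
2\int_{|x|\le3R}f'^2|\nabla v|^2+b(a',c)\;,
\]
with a polynomial $b$ that depends only on $R$. For $V_j$, the minimum is attained at $v_j=h^{(j)}_1/f^{(j)}$, and the boundary constants $c_j$ are bounded. We use $v_j$ as a trial function for $W$. Since $f\le f^{(j)}$, dominated convergence gives:
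\[
\limsup_{\delta\to0}8\pi a_p(W)^3\le8\pi a_p(V_j)^3+b(a,c_j)-b(a(V_j),c_j)\;.
\]
By (a), the right side tends to $8\pi a_p^3$ as $j\to\infty$.
\end{proof}

\section{Expectations in the free Fermi gas}\label{app:vac}

If $Y_0=L^{-3m/2}\sum\hat Y(k_1,\dots,k_m)\hat d^*_{k_1\alpha_1}\cdots\hat d^*_{k_m\alpha_m}$ with distinct types, we call $\hat Y$ the coefficient of $Y$. Then $\|Y\|_\Omega=\|\hat Y\|_2$. We ignore overall signs and reflections of momenta.

\begin{lemma}\label{lem:vac}
(a) The functions $w,I_{pp},I_{hh},I_\up,I_\dn$ are in $L^2$, and in that norm they depend continuously on $(k_\up,k_\dn)$. Multiplied by $8\pi a$, they equal, in this order, the coefficients of
\[
T_{c\sigma}\;,\qquad\xi\;,\qquad\psi(b_\up,b_\dn)\;,\qquad\psi(b_\dn,c_\up)\;,\qquad\psi(b_\up,c_\dn)\;,
\]
up to errors $O(\eps^{5/4})$ in $L^2$. Replacing $c$ by $c^<$ in the last two operators costs $O(\eps K^{-1/2})$.

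(b) The constant in (\ref{eq:eO}) satisfies $e_\Omega=8\pi a\rho_\up\rho_\dn+(8\pi a)^2\cF_2+e_r+O(\eps^4)$.
\end{lemma}
\begin{proof}
(a) Write $D^{-1}=\int_0^\infty e^{-tD}dt$ and $(2p^2)^{-1}=\int_0^\infty e^{-2tp^2}dt$, where $p=(k-k')/2$. On the support of $w$, the function $e^{-tD}$ is a product of four lines, which satisfy (\ref{eq:lines}) without the exponential factor.

At time $t$, the integrand of $w$ has $L^2$ norm at most $Cm_b^2m_c$. The same holds for $I_{hh}$, $I_\up$ and $I_\dn$. Indeed, the convolution of the two integrated lines is bounded by $Cm_b^2$, and for $I_{hh}$ it is supported in $|k+k'|\le2$. For $I_{pp}$, the argument of Lemma \ref{lem:xi} gives the bound $Ct^{-1/2}(1+t)^{-1}$. These bounds are integrable. Continuity follows by dominated convergence.

The coefficients of the five operators are obtained by inserting $\hat g(p)$ in these integrals and multiplying $e^{-tD}$ by $e^{-4\eps^2t}$. For $\xi$ one also omits $t<\eps^2$, which costs $O(\eps^2)$. We have $|\hat g(p)-8\pi a|\le C\eps(\eps|p|)^{1/4}$ and $1-e^{-4\eps^2t}\le C(\eps^2t)^{1/8}$. The errors are therefore bounded by the previous integrands times $C\eps^{5/4}(t^{-1/8}+t^{1/8})$, and these are still integrable.

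Finally, a particle with $|k|>K$ provides an extra factor $e^{-tK^2/4}$, and $\int m_ce^{-tK^2/4}dt\le CK^{-1/2}$.

(b) We have $\mathcal D=\int_q\int_{q'}\int_p\hat g(p)^2Q/(D+4\eps^2)$, with $D=2p^2-2p_0^2$. Since $w\in L^2$, dropping $4\eps^2$ costs $O(\eps^4)$. Using $\gamma=\int_p\hat g^2/(2p^2)$, we obtain:
\[
\gamma\rho_\up\rho_\dn-\mathcal D=(8\pi a)^2\cF_2+\int_q\int_{q'}\int_p\big(\hat g(p)^2-\hat g(0)^2\big)\Big(\frac1{2p^2}-\frac QD\Big)+O(\eps^4)\;.
\]
As $g$ is even, $|\hat g(p)^2-\hat g(0)^2|\le C\eps^4p^2$. So the region $|p|\le4$ contributes $O(\eps^4)$. For $|p|>4$, the last factor is $-p_0^2/(2p^4)+O(p^{-6})$.

Let $\varphi_0=a/|x|$. The function $\varphi-\varphi_0$ is supported in $|x|\le\eps$ and has $L^1$ norm $O(\eps^3)$. Its Fourier transform is $(\hat g(p)-\hat g(0))/(2p^2)$. Consequently:
\[
\int_p\frac{\hat g(p)^2-\hat g(0)^2}{2p^4}=2\int(\varphi^2-\varphi_0^2)\;,\qquad2\hat g(p_0)-2\hat g(0)=4p_0^2\int(\varphi-\varphi_0)+O(\eps^4)\;.
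\]
The total coefficient of $p_0^2$ in the integrand of $e_\Omega$ is thus $2\int[(1-\varphi_0)^2-(1-\varphi)^2]=4\pi a^2r_e$. Since $\int_q\int_{q'}p_0^2=\frac3{20}\rho_\up\rho_\dn(k_\up^2+k_\dn^2)$, this term equals $e_r$.
\end{proof}

\end{document}
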